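\documentclass[runningheads,11pt]{llncs}
\usepackage[margin=1.2in]{geometry}
\usepackage{mathtools, amssymb}
\usepackage[colorlinks, allcolors=blue!60!black]{hyperref}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\eps{\varepsilon}
\def\EE{\mathop{\mathbf E}}
\def\FF{\mathbb F}
\def\CCC{\mathcal C}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\begin{document}

\title{The Order of Magnitude of $r(3,\dots,3,t)$\\
       via 1-norm Decoding of Sparse Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{The Order of Magnitude of $r(3,\dots,3,t)$}
\institute{}
\maketitle

\begin{abstract}
    We prove that, for every fixed $k$, the Ramsey number of $k$ triangles
    versus a clique of order $t$ is $\Theta(t^{k+1}/\log^k t)$.  In particular
    $r(3,3,t) = \Theta(t^3/\log^2 t)$.  We also prove that $r(C_4,C_4,K_t) =
    \Theta(t^2/\log^2 t)$.  Alon and R\"odl had determined these numbers up to
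    polylogarithmic factors.

    \smallskip

    Both results follow from a container theorem for pseudorandom graphs that
    loses one logarithm where the classical one loses two.  To prove it, we
    regard a large sparse vertex set as a planted structure and list-decode it
    from few samples.  The decoder adapts the entry-wise product test for
    semirandom planted clique, and its analysis uses $1$-norm bounds, as
    does that of Guruswami and Wang.
\end{abstract}

\section{Introduction}

    Many lower bounds in Ramsey theory start from an algebraic graph and
    destroy its large independent sets by a random operation.  Multicolor
    Ramsey numbers are a standard testing ground for this approach.  Let
    $r_k(H;K_t)$ be the least $N$ such that every coloring of the edges of
    $K_N$ with $k+1$ colors has a copy of $H$ in one of the first $k$ colors
    or a copy of $K_t$ in the last color.  Thus $r_1(K_3;K_t) = r(3,t)$ and
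    $r_2(K_3;K_t) = r(3,3,t)$.

    For one triangle, the order of magnitude is $t^2/\log t$, by Ajtai,
    Koml\'os, and Szemer\'edi \cite{AKS80} and Kim \cite{Kim95}.  For two
    triangles, even the 1979 conjecture of Erd\H os and S\'os that
    $r(3,3,t)/r(3,t) \to \infty$ stayed open until Alon and R\"odl \cite{AR05}
    found the correct power of $t$ for all $k$.  After refinements by Sudakov
    (see \cite{AR05}) and by He and Wigderson \cite{HW20}, the bounds are
    \[
        \Omega\bigl(t^{k+1}/\log^{2k} t\bigr)
        \le r_k(K_3;K_t) \le O\bigl(t^{k+1}/\log^k t\bigr).
    \]

    The gap comes from one counting lemma.  Take a $d$-regular graph on $n$
    vertices whose nontrivial eigenvalues are $O(\sqrt d)$, and put
    \[ m \coloneqq n/d, \qquad M \coloneqq n/\sqrt d = \sqrt{mn}. \]
    Independent sets have size $O(M)$.  Alon and R\"odl showed that there are
    only $O(M)^t$ independent $t$-tuples once $t \ge m \log^2 n$.  To match
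    the upper bound, we need this count already at $t = \Theta(m \log n)$.

    The same extra logarithm appears in the two-color bounds of Mubayi and
    Verstraete \cite{MuV24}, Mattheus and Verstraete \cite{MaV24}, and
    Brada\v c \cite{Bra26}.  There it has recently been almost removed.
    OpenAI \cite{OAI26a,OAI26b} proved $r(s,t) = t^{s-1}/(\log t)^{s-2+o(1)}$
    for $s \ge 5$, and Chen \cite{Che26} and Lin and Zhang \cite{LZ26} deduced
    the case $s = 4$.  These results leave a factor $(\log t)^{o(1)}$
    undetermined.  To our knowledge, the order of magnitude of $r_k(K_3;K_t)$
    was open for every $k \ge 2$.  We determine it.

    \begin{theorem} [main]                                   \label{thm:main}
        For every fixed $k \ge 1$, we have
        $r_k(K_3;K_t) = \Theta(t^{k+1}/\log^k t)$.
    \end{theorem}

    The case $k = 1$ is Kim's theorem.  Alon and R\"odl also treated several
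    bipartite graphs $H$.  They found the order of $r_k(H;K_t)$ for $k \ge 3$,
    and a polylogarithmic gap remained at $k = 2$.  We close that gap too.

    \begin{theorem}                                           \label{thm:bip}
        We have $r_2(H;K_t) = \Theta((t/\log t)^a)$ in each of the following
        cases: $H = K_{a,b}$ with fixed $a \ge 2$ and $b > (a-1)!$, which
        includes $H = C_4$; $H = C_6$ with $a = 3/2$; and $H = C_{10}$ with
        $a = 5/4$.
    \end{theorem}

    Both theorems rest on a container theorem.  Fix an integer $s \ge 3$ and a
    constant $C_0 \ge 1$.  Call a $d$-regular graph on $n$ vertices
    \emph{admissible} if
    \begin{itemize} \itemsep=0.5ex
        \item $d \ge n^{1/C_0}$;
        \item all eigenvalues but the top one are at most $C_0 \sqrt d$ in
            absolute value; and
        \item any $s$ distinct vertices have at most $C_0$ common neighbors.
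    \end{itemize}
    Loops are allowed.  A loop adds one to the degree, and an independent set
    may not contain a vertex with a loop.

    \begin{theorem} [containers]                             \label{thm:cont}
        There is $C = C(s,C_0)$ such that every large enough admissible graph
        has families $\CCC_1, \CCC_2, \dotsc$ of vertex sets with the following
        properties.  The family $\CCC_P$ has at most $n^{CPm}$ members, each of
        size at most $Ce^{-P}M$.  Every independent set lies in a member of
        some $\CCC_P$.

        Consequently, if $t \ge 2Cm\log n$, then at most $(CM)^t$ sequences of
        $t$ vertices (repetitions allowed) form an independent set.
    \end{theorem}

    Our approach has a counterpart in the semirandom planted clique problem.
    B{\l}asiok, Buhai, Kothari, and Steurer \cite{BBKS24} list-decode a hidden
    clique by guessing three of its vertices, multiplying their columns in the
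    adjacency matrix entry by entry, and keeping the vertices whose columns
    have a large inner product with the result.  Guruswami and Wang
    \cite{GW25}, building on Wootters \cite{Woo13}, saved logarithmic factors
    by analyzing this test with $1$-norms in place of $2$-norms.

    For us, the hidden object is a nearly independent set $S$ whose size is
    close to $M$.  The graph is not random, and the bound on common neighbors
    takes over the job of the random edges.  We decode $S$ as follows.
    \begin{itemize} \itemsep=0.5ex
        \item Sample about $m$ vertices of $S$, and discard every vertex with
            many neighbors among them.  A small constant fraction of the graph
            survives.
        \item Sample $s$ further batches from $S$.  Turn each batch into a
            vector, multiply the vectors entry by entry, and restrict the
            product to the survivors.  The vertices that correlate with it are
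            the new survivors.
        \item Repeat the second step.  Each round roughly squares the surviving
            fraction while using half as many samples as the round before.
    \end{itemize}
    The sample sizes form a geometric series.  So $O(m)$ vertices suffice to
    locate $S$, whereas the classical method of Kleitman and Winston
    \cite{KW82} records $m \log n$ of them.  Theorem~\ref{thm:main} needs only
    $s = 3$.

    The closest earlier result is the sparse-pair description theorem for
    points and hyperplanes in \cite{OAI26a,OAI26b}.  Scoring vertices by
    several independent Poisson batches appears there, and so does the
    resampling behind our Lemma~\ref{lem:post}.  That work controls the score
    by high moments and polynomial bounds on rich lines, and its descriptions
    are too long for our purpose by a small power of $\log n$.  We avoid this
    loss by using shrinking rounds, for which two moments suffice.

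\paragraph{Plan of the paper.}

    Section~\ref{sec:score} describes the decoder.
    Section~\ref{sec:reduce} reduces Theorem~\ref{thm:cont} to a statement
    about one round.
    Section~\ref{sec:1norm} proves that statement from two $1$-norm bounds,
    with one variance computation deferred to Appendix~\ref{app:var}.
    Section~\ref{sec:wrap} supplies the graphs and derives the Ramsey bounds.

\section{Score the Vertices}                                \label{sec:score}

    We first set up notation and then describe the three parts of the decoder.
    Let $G$ be an admissible graph on $V$, with $n$ large.  Implied constants
    depend only on $s$ and $C_0$, and logarithms are natural.  Counting
    $s$-subsets of neighborhoods gives $n\binom ds \le C_0 \binom ns$, so
    $m = \Omega(n^{1/s})$.

    Let $A$ be the $0/1$ adjacency matrix and $J$ the all-ones matrix.  Put
    $B \coloneqq J - mA$, and let $B^x$ be the $x$th column of $B$.  Since $B$
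    annihilates the constant vectors, the eigenvalue bound gives
    \begin{equation}
        \|Bf\|_2 \le C_0 M \|f\|_2 \quad \text{for all } f.     \label{eq:op}
    \end{equation}
    The \emph{load} of a vertex $v$ from a nonempty set $X$ is $\ell_X(v)
    \coloneqq m|N(v) \cap X|/|X|$.  Taking $f = 1_X/|X|$ in \eqref{eq:op}, we
    obtain
    \begin{equation}
        \sum_v (1 - \ell_X(v))^2 \le \frac{C_0^2M^2}{|X|},
        \qquad
        \bigl|\{v : \ell_X(v) \le 1/2\}\bigr| \le \frac{4C_0^2M^2}{|X|}.
                                                              \label{eq:load}
    \end{equation}
    Put $\eps \coloneqq 10^{-3}$.  Call a nonempty set $S$ \emph{sparse} if
    $\ell_S(v) \le \eps$ for all $v \in S$.  By \eqref{eq:load}, a sparse set
    has size at most $2C_0M$.

    The hidden set will be a sparse set $S$ with
    \begin{equation}
        |S| \ge e^{-P}M, \qquad 1 \le P \le c_0 \log n,          \label{eq:S}
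    \end{equation}
    where $P$ is an integer and $c_0 > 0$ is a small constant chosen later.
    We write $\ell$ for $\ell_S$.  A vertex $v$ is \emph{light} if $\ell(v) \le
    10\eps$, and \emph{heavy} otherwise.

    A \emph{batch of rate $\kappa$} is a random multiset that contains each
    vertex of $S$ an independent Poisson number of times, with mean $\kappa
    m/|S|$.  Its expected size is $\kappa m$.  The number of its elements
    adjacent to $v$ is Poisson with mean $\kappa\ell(v)$.

\paragraph{The sieve.}

    Draw a batch of rate $K$.  Let $E_0$ be the set of vertices adjacent to at
    most $3\eps K$ of its elements.

    \begin{lemma}                                           \label{lem:sieve}
        Fix a constant $C_2$, and let $c_0$ be small enough in terms of it.
        Let $K$ be a large enough constant multiple of $P$.  Then some outcome
        of the sieve uses at most $10Km$ samples and satisfies $|E_0| \le
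        e^{-C_2P}n$ and
        \begin{equation}
            |S \setminus E_0| \le \frac{|S|}{10},
            \qquad
            \sum_{\text{heavy } v \in E_0} |1 - \ell(v)|^s (1 + \ell(v))
            \le \frac{|S|}{200 \cdot 3^s}.                   \label{eq:sieve}
        \end{equation}
    \end{lemma}

    \begin{proof}
        By the Poisson tail bounds, a vertex of $S$ is discarded with
        probability at most $e^{-\eps K}$, and a heavy vertex $v$ survives with
        probability at most $e^{-K\ell(v)/8} \le e^{-\eps K}$.  By
        \eqref{eq:load}, the number of light vertices is $O(e^PM) =
        O(e^Pn/\sqrt d)$.  This is at most $e^{-C_2P}n/2$ when $c_0$ is small.
        Again by \eqref{eq:load}, the sum in \eqref{eq:sieve} has expectation
        at most
        \[
            O(e^{2P}|S|) \cdot \sup_{z \ge 10\eps} (1+z)^{s-1} e^{-Kz/8}
            = O(e^{2P-\eps K}|S|).
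        \]
        So when $K/P$ is large, Markov's inequality shows that each of the
        four requirements fails with probability at most $1/10$. \qed
    \end{proof}

\paragraph{A round.}

    The input is a set $E \subseteq E_0$ and a rate $0 < \kappa \le 1$.  Draw
    $s$ independent batches of rate $\kappa$, and put
    \[
        Z_i(v) \coloneqq
        1[\text{$v$ has no neighbor in the $i$th batch}] - e^{-\kappa},
        \qquad T \coloneqq Z_1 \odot \dots \odot Z_s,
    \]
    where $\odot$ is the entry-wise product.  The \emph{score} of a vertex $x$
    and the passing mark are
    \[
        Y(x) \coloneqq \langle B^x, 1_E \odot T \rangle,
        \qquad \tau \coloneqq (\kappa/3)^s |S|/8.
    \]
    Run this test twice, independently.  The output $E'$ is the set of $x \in
    E_0$ that score at least $\tau$ both times.  Note that $E'$ need not be a
    subset of $E$, so a vertex of $S$ that is lost in one round can return in
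    the next.

\paragraph{Post-processing.}

    The rounds will recover only half of $S$.  The next lemma recovers the
    rest.  It uses $m \log n$ samples, but each costs only $O(P)$ bits.

    \begin{lemma}                                            \label{lem:post}
        For every set $W$ with $|W| \le e^{O(P)}M$, there is a family of
        $n^{O(Pm)}$ sets with the following property.  If $S$ is sparse,
        satisfies \eqref{eq:S}, and has $|S \cap W| \ge |S|/2$, then some
        member $U$ of the family has $U \supseteq S$ and $|U| = O(e^PM)$.
    \end{lemma}

    \begin{proof}
        Let $h$ be a large constant multiple of $m \log n$, rounded up.  Draw
        $h$ independent uniform elements of $W$, and let $U$ be the set of
        vertices adjacent to at most $h/(4m)$ of them.

        Fix $S$ and put $X \coloneqq S \cap W$.  With probability
        $e^{-O(Ph)}$, all $h$ elements fall in $X$.  Condition on this event.
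        By the Chernoff bound and a union bound, with probability at least
        $1/2$ the set $U$ contains every $v$ with $\ell_X(v) \le 2\eps$ and no
        $v$ with $\ell_X(v) \ge 1/2$.  Then $U \supseteq S$, because $\ell_X
        \le 2\ell_S$, and $|U| = O(e^PM)$ by \eqref{eq:load}.

        Thus one trial succeeds for $S$ with probability at least some $p =
        e^{-O(Ph)}$.  There are at most $2^n$ sets $S$, so with positive
        probability $\lceil n/p \rceil$ independent trials include a success
        for each of them. \qed
    \end{proof}

\section{The Reduction to a Single Round}                  \label{sec:reduce}

    Put $\beta \coloneqq d^{-1/(2s)}$, and associate with a round of rate
    $\kappa$ the quantity $\Lambda \coloneqq e^P/\kappa$.  In this section we
    derive Theorem~\ref{thm:cont} from the following statement.
    \begin{quote}
        $(\clubsuit)$ There is a constant $C_1 \ge 1$, depending only on $s$
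        and $C_0$, with this property.  Suppose that $E_0$ satisfies
        \eqref{eq:sieve} and that $E \subseteq E_0$ satisfies
        \[
            |E \cap S| \ge |S|/2, \qquad |E| \le \delta n, \qquad
            \max(\delta, \beta) \le \Lambda^{-C_1}.
        \]
        Then some outcome of the round uses at most $20s\kappa m$ samples and
        satisfies
        \[
            |E' \cap S| \ge |S|/2, \qquad
            |E'| \le \Lambda^{C_1}(\delta^2 n + M).
        \]
    \end{quote}

\subsection{From One Round to Sparse Sets}

    Halving $\kappa$ doubles $\Lambda$, so the loss in $(\clubsuit)$ grows
    exponentially with the number of rounds.  The gain from squaring $\delta$
    grows doubly exponentially, and it stays ahead.

    \begin{proposition}                                     \label{prop:list}
        Assume $(\clubsuit)$.  There is $c_0 > 0$ such that, for each integer
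        $1 \le P \le c_0 \log n$, some family of $n^{O(Pm)}$ sets of size
        $O(e^PM)$ contains a superset of every sparse set of size at least
        $e^{-P}M$.
    \end{proposition}

    \begin{proof}
        Fix such a sparse set $S$, and take $E_0$ from Lemma~\ref{lem:sieve}
        with $C_2 \coloneqq 8C_1$.  For $j \ge 0$, put
        \[
            \kappa_j \coloneqq 2^{-j}, \qquad
            \Lambda_j \coloneqq 2^j e^P, \qquad
            \delta_j \coloneqq \exp\bigl(-(3/2)^j C_2 P\bigr).
        \]
        Since $(3/2)^j P \ge (P+j)/2$, we have $2\Lambda_j^{C_1} \le
        \delta_j^{-1/2}$.  Let $j_*$ be the least $j$ with $\delta_j^2 n < M$.
        Then $j_* = O(\log\log n)$.  Hence $\beta \le \Lambda_j^{-C_1}$ for all
        $j \le j_*$, provided that $c_0$ is small.

        Suppose that $E_j \subseteq E_0$ contains half of $S$ and has size at
        most $\delta_j n$, as is true for $j = 0$.  If $j < j_*$, then
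        $(\clubsuit)$ with rate $\kappa_j$ gives a set $E_{j+1} \subseteq E_0$
        that contains half of $S$ and satisfies
        \[
            |E_{j+1}| \le 2\Lambda_j^{C_1}\delta_j^2 n
            \le \delta_j^{3/2} n = \delta_{j+1} n.
        \]
        On reaching $E_{j_*}$, apply $(\clubsuit)$ once more, now with rate
        $1$.  The output $W$ contains half of $S$ and has size at most
        $2e^{C_1P}M$.

        The set $W$ is determined by $P$, the number $|S|$, and $O(\log\log n)$
        batches of total size $O(Pm) + \sum_j O(2^{-j}m) = O(Pm)$.  So only
        $n^{O(Pm)}$ sets $W$ arise as $S$ varies.  Apply Lemma~\ref{lem:post}
        to each of them. \qed
    \end{proof}

\subsection{From Sparse Sets to Independent Sets}

    An independent set may be far too small to decode.  We therefore decode
    its largest sparse superset.  Maximality then ensures that the
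    Kleitman--Winston algorithm does not get stuck.

    \begin{proposition}                                     \label{prop:cont}
        Statement $(\clubsuit)$ implies Theorem~\ref{thm:cont}.
    \end{proposition}

    \begin{proof}
        Let $I$ be a nonempty independent set.  It is sparse, so we may choose
        a sparse set $S \supseteq I$ of maximum size.  Let $P$ be the least
        positive integer with $|S| \ge e^{-P}M$.  Since $|S| \le 2C_0M$, we
        have $|S| = O(e^{-P}M)$.  If $P \le c_0\log n$, take $U \supseteq S$
        from Proposition~\ref{prop:list}.  Otherwise take $U \coloneqq V$.  In
        both cases $\log(|U|/|S|) = O(P)$.

        We now shrink $U$, keeping $I$ inside it.  While $|U| > |S|$, the set
        $U$ is not sparse.  Let $v$ be its first vertex, in a fixed order of
        $V$, with $\ell_U(v) > \eps$.
        \begin{itemize} \itemsep=0.5ex
            \item If $v \notin I$, delete $v$ from $U$.
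            \item If $v \in I$, record $v$ and delete $N(v)$ from $U$.
        \end{itemize}
        A step of the second kind multiplies $|U|$ by at most $1 - \eps/m$, so
        $O(Pm)$ vertices are recorded.  The final set contains $I$ and has size
        at most $|S|$.  Put it in $\CCC_P$.

        The process can be replayed from the initial $U$, the number $|S|$, and
        the set of recorded vertices.  Hence $|\CCC_P| \le n^{CPm}$ for a
        suitable $C$.  For $t \ge 2Cm\log n$, the number of independent
        sequences of length $t$ is then at most
        \[
            \sum_{P \ge 1} n^{CPm} (Ce^{-P}M)^t
            \le (CM)^t \sum_{P \ge 1} e^{-Pt/2} \le (CM)^t,
        \]
        as claimed. \qed
    \end{proof}

\section{The 1-norm Bounds}                                 \label{sec:1norm}

    We now prove $(\clubsuit)$.  One $1$-norm bound shows that most of $S$ has
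    a high expected score.  A second one shows that the entries of $T$
    fluctuate as if they were nearly uncorrelated.

    Since $\Lambda \ge e$, the notation $\Lambda^{O(1)}$ absorbs constants.
    None of the exponents that it hides depends on $C_1$.  For example, $\tau
    \ge \Lambda^{-O(1)}M$.  Put
    \[ \psi(v) \coloneqq \EE[Z_i(v)] = e^{-\kappa\ell(v)} - e^{-\kappa}. \]
    Then $\psi \ge 0$ on the light vertices and $\psi \ge \kappa/3$ on $S$.
    Moreover,
    \begin{equation}
        |\psi(v)| \le \min\bigl(1, \kappa|1 - \ell(v)|\bigr),
        \qquad \|\psi\|_2^2 = O(e^PM),                         \label{eq:psi}
    \end{equation}
    where the second bound follows from the first and \eqref{eq:load}.

\subsection{The Mean}

    The expected score is $\bar Y \coloneqq Bf$, where $f(v) \coloneqq
    1_E(v)\psi(v)^s$.  Using the $2$-norm bound \eqref{eq:op} on the rows in
    $S$ would cost a factor $e^{O(P)}$, and we need a constant fraction of $S$
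    to pass.  The $1$-norm has no such loss, because the $v$th column of $mA$,
    restricted to $S$, has $1$-norm exactly $\ell(v)|S|$.

    \begin{lemma}                                            \label{lem:mean}
        At least $96\%$ of the vertices $x \in S$ have $\bar Y(x) \ge 2\tau$.
    \end{lemma}

    \begin{proof}
        Let $F$ be the sum of $f$ over the light vertices.  Since $E$ contains
        half of $S$, we have $F \ge (\kappa/3)^s|S|/2 = 4\tau$.  Also
        \[
            \bar Y(x) - F
            = \sum_{\text{heavy } v} f(v) - m \sum_{v \in N(x)} f(v).
        \]
        The triangle inequality, \eqref{eq:psi}, and \eqref{eq:sieve} give
        \begin{align*}
            \frac1{|S|} \sum_{x \in S} |\bar Y(x) - F|
            & \le \sum_{\text{light } v} \ell(v) f(v)
                + \sum_{\text{heavy } v} (1 + \ell(v)) |f(v)|
            \\ & \le \frac F{100} + \frac{\kappa^s|S|}{200 \cdot 3^s}
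            \le \frac F{50}.
        \end{align*}
        So $\bar Y(x) < F/2$ for at most $4\%$ of the vertices of $S$. \qed
    \end{proof}

\subsection{The Fluctuations}

    Put $\ell(u,v) \coloneqq m|N(u) \cap N(v) \cap S|/|S|$, which is at most
    $\min(\ell(u), \ell(v))$.  The covariance of $Z_i(u)$ and $Z_i(v)$ is
    \[
        c(u,v) \coloneqq e^{-\kappa(\ell(u) + \ell(v) - \ell(u,v))}
        \bigl(1 - e^{-\kappa\ell(u,v)}\bigr),
    \]
    and so
    \begin{equation}
        0 \le c(u,v) \le \kappa\,\ell(u,v)\,e^{-\kappa\ell(u)}.  \label{eq:c}
    \end{equation}
    Multiplying $s$ independent centered vectors raises each covariance to the
    power $s$.  The next lemma says that the rows of the resulting matrix have
    small $1$-norm.  This is where the bound on common neighbors enters, and
    it is the reason for taking at least three factors.

    \begin{lemma}                                             \label{lem:row}
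        Every vertex $u$ satisfies
        $(1 + \ell(u)) \sum_v c(u,v)^s \le \Lambda^{O(1)}$.
    \end{lemma}

    \begin{proof}
        Put $X \coloneqq N(u) \cap S$ and $n_v \coloneqq |X \cap N(v)|$.
        Regularity and the bound on common neighbors give
        \[
            \sum_v n_v = d|X|, \qquad
            \sum_v \binom{n_v}s \le C_0 \binom{|X|}s.
        \]
        Since $z^s = O(z + \binom zs)$ for integers $z \ge 0$, it follows that
        $\sum_v n_v^s = O(d|X| + |X|^s)$.  Multiply this by $(m/|S|)^s$, and
        use $m/|S| \le e^P/\sqrt d$ and $s \ge 3$.  The result is
        \[ \sum_v \ell(u,v)^s = O\bigl(e^{sP}\ell(u) + \ell(u)^s\bigr). \]
        The lemma now follows from \eqref{eq:c}, because $z^j e^{-s\kappa z} =
        O(\kappa^{-j})$ for $z \ge 0$ and $0 \le j \le s+1$. \qed
    \end{proof}

    We can now count the vertices that pass.

    \begin{lemma}                                           \label{lem:false}
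        We have $\EE|E'| \le \Lambda^{O(1)}(\delta^2 n + M)$.
    \end{lemma}

    \begin{proof}
        Write $T = T^\circ + R$, where $T^\circ \coloneqq (Z_1 - \psi) \odot
        \dots \odot (Z_s - \psi)$.  A vertex that passes a test receives at
        least $\tau/2$ from $R$ or from $T^\circ$.

        Consider $R$ first.  All entries of $Z_i$ and $Z_i - \psi$ lie in
        $[-1,1]$.  Replacing one factor at a time shows that $|R(v)| \le
        s|\psi(v)|$.  By \eqref{eq:op} and \eqref{eq:psi}, we have $\|B(1_E
        \odot R)\|_2^2 = O(e^PM^3)$.  So, in every outcome, at most
        $\Lambda^{O(1)}M$ vertices receive $\tau/2$ or more from $R$.

        Next consider $T^\circ$.  For every fixed vector $w$,
        Lemma~\ref{lem:row} gives the one-sided isometry bound
        \[
            \EE\bigl[\langle w, T^\circ \rangle^2\bigr]
            = \sum_{u,v} w(u)w(v)c(u,v)^s
            \le \sum_u w(u)^2 \sum_v c(u,v)^s
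            \le \Lambda^{O(1)}\|w\|_2^2.
        \]
        Take $w \coloneqq 1_E \odot B^x$.  Since $M^2 = mn$, we have
        \[
            \|w\|_2^2 \le |E| + m^2|E \cap N(x)|
            \le \delta M^2 (1 + \ell_E(x)).
        \]
        By Chebyshev's inequality, $x$ receives $\tau/2$ or more from
        $T^\circ$ with probability at most $\Lambda^{O(1)}\delta(1 +
        \ell_E(x))$.  The two tests are independent.  So the expected number
        of vertices for which this happens twice is at most
        \[
            \Lambda^{O(1)}\delta^2 \sum_x (1 + \ell_E(x))^2
            \le \Lambda^{O(1)}\delta^2 \Bigl(n + \frac{M^2}{|E|}\Bigr),
        \]
        by \eqref{eq:load}.  Finally, $\sqrt d = \beta^{-s} \ge e^{3P}$ implies
        $|E| \ge |S|/2 \ge m$, and hence $M^2/|E| \le n$. \qed
    \end{proof}

    The preceding proof gives up on $\Lambda^{O(1)}M$ vertices, which might
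    include all of $S$.  On $S$ we therefore need a finer estimate.  It also
    follows from Lemma~\ref{lem:row}, and we prove it in
    Appendix~\ref{app:var}.

    \begin{lemma}                                             \label{lem:var}
        We have $\frac1{|S|}\sum_{x \in S} \Var Y(x) \le
        \Lambda^{O(1)}(\delta + \beta)M^2$.
    \end{lemma}

    To conclude $(\clubsuit)$, let $x$ be a uniform vertex of $S$.  By
    Lemma~\ref{lem:var}, the event $|Y(x) - \bar Y(x)| > \tau$ has probability
    at most $\Lambda^{O(1)}(\delta + \beta)$.  This is below $0.005$ when $C_1$
    is large.  Together with \eqref{eq:sieve} and Lemma~\ref{lem:mean}, we get
    \[ \Pr[x \notin E'] \le 0.1 + 0.04 + 2 \cdot 0.005 = 0.15. \]
    So $E'$ misses more than half of $S$ with probability at most $0.3$.  By
    Lemma~\ref{lem:false} and Markov's inequality, the bound on $|E'|$ fails
    with probability at most $0.1$ when $C_1$ is large.  The bound on the
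    number of samples also fails with probability at most $0.1$.  Hence some
    outcome satisfies all three requirements.  This proves $(\clubsuit)$, and
    with it Theorem~\ref{thm:cont}.

\section{From Containers to Colorings}                       \label{sec:wrap}

    It remains to find admissible graphs and to superimpose random copies of
    them, as in \cite{AR05,HW20}.  The upper bounds in Theorems~\ref{thm:main}
    and~\ref{thm:bip} are known, and Appendix~\ref{app:upper} recalls their
    proofs.

\subsection{Triangles}

    We need the density and the eigenvalues of Alon's triangle-free graph
    \cite{Alo94}, together with the bound on common neighbors of Brown's graph
    \cite{Bro66}.  Like Brown, we use spheres that contain no lines.

    Let $q \equiv 2 \pmod 3$ be a large prime, so that $z^2 + z + 1$ is
    irreducible over $\FF_q$.  Let $G_q$ be the graph on $\mathrm{SL}_2(\FF_q)$
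    in which $x$ and $y$ are adjacent if $\tr(x^{-1}y) = -1$.  This relation is
    symmetric, since $\tr g = \tr g^{-1}$ in $\mathrm{SL}_2$, and it has no
    loops.  Let $V_0$ be the set of vertices whose top left entry lies in
    $\{1, \dots, \lfloor q/3 \rfloor\}$.

    \begin{lemma}                                           \label{lem:graph}
        The graph $G_q$ has $n = q^3 - q$ and $d = q^2 - q$, and it is
        admissible with $s = 3$ and $C_0 = 5$.  The set $V_0$ has size at least
        $n/4$ and spans no triangle.
    \end{lemma}

    \begin{proof}
        The elements of trace $-1$ form one conjugacy class, of size $q^2 - q$,
        and $G_q$ is its Cayley graph.  So the eigenvalues are
        $d\chi(g)/\chi(1)$, where $g$ is in this class and $\chi$ runs over the
        irreducible characters.  The character table of $\mathrm{SL}_2(\FF_q)$
        \cite[Section~5.2]{FH91} shows that every nontrivial $\chi$ has
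        $\chi(1) \ge (q-1)/2$, and that $|\chi(g)| \le 2$ whenever $g$ has no
        eigenvalue in $\FF_q$.  Hence the nontrivial eigenvalues of $G_q$ are
        at most $4q \le 5\sqrt d$ in absolute value.

        On the space of $2 \times 2$ matrices, consider the nondegenerate
        symmetric bilinear form
        \[ (x,y) \coloneqq \det(x+y) - \det x - \det y. \]
        We have $(w,w) = 2\det w$, and $(x,y) = \tr(x^{-1}y)$ when $\det x =
        1$.  We claim that, for adjacent $x$ and $y$,
        \begin{equation}
            (x,w) = (y,w) = \det w = 0 \quad\text{implies}\quad w = 0.
                                                             \label{eq:aniso}
        \end{equation}
        If $w \ne 0$, then $x^{-1}w = uv^\top$ for nonzero column vectors $u$
        and $v$.  Put $g \coloneqq y^{-1}x$.  The first two equations say that
        $v^\top u = v^\top gu = 0$, so $u$ is an eigenvector of $g$.  This is
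        impossible, because the characteristic polynomial of $g$ is $z^2 + z +
        1$.

        Suppose that $x_1, x_2, x_3$ form a triangle, and put $w \coloneqq x_1
        + x_2 + x_3$.  Then $(x_i,w) = 2 - 1 - 1 = 0$ for each $i$.  Hence
        $(w,w) = 0$, and \eqref{eq:aniso} gives $w = 0$.  Three top left
        entries from $\{1, \dots, \lfloor q/3 \rfloor\}$ cannot sum to zero in
        $\FF_q$, so $V_0$ spans no triangle.  Its size is $\lfloor q/3 \rfloor
        q^2 \ge n/4$.

        Next, no neighborhood $N(x)$ contains three points of an affine line.
        Otherwise write the line as $\{y + zw : z \in \FF_q\}$ with $y \in
        N(x)$ and $w \ne 0$.  Then $(x,w) = 0$, and the polynomial
        \[ \det(y + zw) - 1 = z\,(y,w) + z^2\det w \]
        has three roots.  So its coefficients vanish, contradicting
        \eqref{eq:aniso}.

        Finally, let distinct vertices $y_1, y_2, y_3$ have a common neighbor
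        $x$.  They are not collinear, and they lie in the affine hyperplane
        $(x,\cdot) = -1$, so they are linearly independent.  Their common
        neighbors thus satisfy three independent linear equations and lie on
        an affine line.  That line meets $N(y_1)$ in at most two points. \qed
    \end{proof}

    Let $C$ be the constant of Theorem~\ref{thm:cont} for these graphs.  Given
    a large $t$, the prime number theorem for progressions provides a prime $q
    \equiv 2 \pmod 3$ with $q = \Theta(t/\log t)$ and $2C(q+1)\log n \le t$.
    Put
    \[
        N \coloneqq \Bigl\lfloor \frac t3
        \Bigl(\frac{\sqrt d}{4C}\Bigr)^k \Bigr\rfloor
        = \Theta\Bigl(\frac{t^{k+1}}{\log^k t}\Bigr),
    \]
    and color $K_N$ as follows.
    \begin{itemize} \itemsep=0.5ex
        \item Give each vertex $k$ labels, all independent and uniform in
            $V_0$.
        \item Give an edge the least color $i \le k$ such that the $i$th labels
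            of its endpoints are adjacent in $G_q$.
        \item If there is no such $i$, give the edge color $k+1$.
    \end{itemize}
    A triangle of color $i \le k$ would give a triangle in $V_0$, so there is
    none.  A set of $t$ vertices is a clique of color $k+1$ only if, for each
    $i$, its $i$th labels form an independent set.  By Theorem~\ref{thm:cont},
    the expected number of such cliques is at most
    \[
        \binom Nt \Bigl(\frac{CM}{|V_0|}\Bigr)^{kt}
        \le \biggl(\frac{eN}t \Bigl(\frac{4C}{\sqrt d}\Bigr)^k\biggr)^t
        \le \Bigl(\frac e3\Bigr)^t < 1.
    \]
    Therefore $r_k(K_3;K_t) > N$, which proves Theorem~\ref{thm:main}.

\subsection{Bipartite Graphs}

    Here we use the same graphs as \cite{AR05}.  We write $\lambda$ for the
    largest absolute value of a nontrivial eigenvalue.
    \begin{itemize} \itemsep=0.5ex
        \item For $H = K_{a,b}$, take the projective norm graph over $\FF_q$,
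            with $q$ an odd prime.  It has $n = q^a - q^{a-1}$ and $d = q^{a-1}
            - 1$, and any $a$ vertices have at most $(a-1)!$ common neighbors
            \cite{ARS99}.  It has $\lambda = q^{(a-1)/2}$ \cite{AR05,Sza03} and
            at most $2q^{a-1}$ loops.
        \item For $H = C_6$, take the polarity graph of a generalized
            quadrangle \cite{LUW99}, with $q$ an odd power of $2$.  It has $n =
            (q^4-1)/(q-1)$, $d = q+1$, $\lambda = \sqrt{2q}$, and $q^2+1$
            loops.
        \item For $H = C_{10}$, take the polarity graph of a generalized
            hexagon \cite{LUW99}, with $q$ an odd power of $3$.  It has $n =
            (q^6-1)/(q-1)$, $d = q+1$, $\lambda = \sqrt{3q}$, and $q^3+1$
            loops.
    \end{itemize}
    In the last two cases, any two vertices have at most one common neighbor.
    So all these graphs are admissible, and all have $n = \Theta(m^a)$.  The
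    vertices without loops induce an $H$-free graph $G'$ on $N \ge n/2$
    vertices.

    Given a large $t$, choose $q$ so that $m = \Theta(t/\log t)$ and $2Cm\log n
    \le t$.  Then $t \le N/2$.  Place two copies of $G'$ on the vertices of
    $K_N$ by independent uniform bijections.  Give the edges of the first copy
    color $1$, the remaining edges of the second copy color $2$, and all other
    edges color $3$.  Colors $1$ and $2$ contain no $H$.  By
    Theorem~\ref{thm:cont}, a fixed set of $t$ vertices is independent in one
    copy with probability at most $(CM)^t/(N-t)^t \le (4C/\sqrt d)^t$.  So the
    expected number of copies of $K_t$ in color $3$ is at most
    \[
        \binom Nt \Bigl(\frac{16C^2}d\Bigr)^t
        \le \Bigl(\frac{16eC^2m}t\Bigr)^t < 1.
    \]
    Hence $r_2(H;K_t) > N = \Omega((t/\log t)^a)$, which proves
    Theorem~\ref{thm:bip}.

\appendix

\section{The Variance on the Hidden Set}                      \label{app:var}

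    We prove Lemma~\ref{lem:var}.  Let $\Gamma(u,v)$ be the covariance of
    $T(u)$ and $T(v)$.  We have
    \[ Y(x) = \sum_{v \in E} T(v) - m\sum_{v \in E \cap N(x)} T(v), \]
    and a uniform $x \in S$ is adjacent to both $u$ and $v$ with probability
    $\ell(u,v)/m$.  Therefore
    \begin{equation}
        \frac1{|S|} \sum_{x \in S} \Var Y(x)
        \le 2\sum_{u,v \in E} |\Gamma(u,v)| \bigl(1 + m\ell(u,v)\bigr).
                                                               \label{eq:var}
    \end{equation}

    Abbreviate $c \coloneqq c(u,v)$ and $\rho \coloneqq \psi(u)\psi(v)$.  The
    batches are independent, so $\Gamma(u,v) = (\rho + c)^s - \rho^s$.  Since
    $|\rho| \le 1$ and $s \ge 3$,
    \[
        |\Gamma(u,v)| \le 2^s c \max(c, |\rho|)^{s-1}
        \le 2^s (c^s + \rho^2 c).
    \]
    Comparing $c$ with $\beta$ shows that $c \le \beta + \beta^{1-s}c^s$.
    Hence
    \[
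        2^{-s}|\Gamma(u,v)|
        \le c^s + \beta^{1-s}\psi(u)^2c^s + \beta\,\psi(u)^2\psi(v)^2.
    \]
    We bound the contributions of these three terms to \eqref{eq:var}.

    Since $\ell(u,v) \le \ell(u)$, Lemma~\ref{lem:row} gives
    \[ \sum_v c(u,v)^s \bigl(1 + m\ell(u,v)\bigr) \le \Lambda^{O(1)}m \]
    for every $u$.  So the first term contributes at most $\Lambda^{O(1)}m|E|
    \le \Lambda^{O(1)}\delta M^2$.  By \eqref{eq:psi} and $m = \beta^sM$, the
    second term contributes at most
    \[
        \Lambda^{O(1)}\beta^{1-s}m\|\psi\|_2^2 \le \Lambda^{O(1)}\beta M^2.
    \]

    For the third term, put $w \coloneqq \psi \odot \psi$.  Then $\|w\|_2^2 \le
    \|w\|_1 = O(e^PM)$ and $(mAw)(x) = \|w\|_1 - (Bw)(x)$.  By \eqref{eq:op},
    \begin{align*}
        \sum_{u,v \in V} w(u)w(v)\bigl(1 + m\ell(u,v)\bigr)
        & = \|w\|_1^2 + \frac1{|S|}\sum_{x \in S} (mAw)(x)^2
        \\ & \le 3\|w\|_1^2 + \frac{2C_0^2M^2\|w\|_2^2}{|S|}
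        = O(e^{2P}M^2).
    \end{align*}
    So the third term also contributes at most $\Lambda^{O(1)}\beta M^2$, and
    the lemma follows.

\section{The Upper Bounds}                                  \label{app:upper}

    The arguments here are known; see \cite{AR05,HW20}.  By \cite{AKS80}, a
    triangle-free graph on $N$ vertices with average degree at most $\Delta$,
    where $2 \le \Delta \le N$, has an independent set of size
    $\Omega(N\log\Delta/\Delta)$.  For fixed $0 < \eta \le 1$, the same
    conclusion holds for graphs with maximum degree at most $\Delta$ and
    $O(N\Delta^{2-\eta})$ triangles.  To see this, keep each vertex with
    probability $\Delta^{\eta/3-1}$, delete one vertex from each surviving
    triangle, and apply the triangle-free case.

    Consider a coloring of $K_N$ with none of the forbidden subgraphs, and let
    $G$ be the union of all colors but the last.  Its independence number is
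    less than $t$.

\paragraph{Triangles.}

    Write $R_k \coloneqq r_k(K_3;K_t)$ and induct on $k$.  We have $R_0 = t$,
    and $R_1 = O(t^2/\log t)$ by \cite{AKS80}.  Let $k \ge 2$.  A neighborhood
    in color $i \le k$ spans no edge of color $i$.  So all degrees of $G$ are
    at most $kR_{k-1} \le \Delta$, for some $\Delta = \Theta(t^k/\log^{k-1}t)$.

    Each triangle of $G$ has a vertex $v$ whose edges to the other two
    vertices $u, w$ have distinct colors $i, j$.  Given $u, w, i, j$, the
    possible vertices $v$ span no edge of color $i$ or $j$, so there are fewer
    than $R_{k-2}$ of them.  Thus $G$ has $O(N\Delta R_{k-2}) =
    O(N\Delta^{2-1/(2k)})$ triangles.  Either $N < \Delta$ or $t =
    \Omega(N\log\Delta/\Delta)$, and in both cases $N = O(t^{k+1}/\log^k t)$.

\paragraph{Bipartite graphs.}

    In each case of Theorem~\ref{thm:bip}, any $z$ vertices span
    $O(z^{2-1/a})$ edges of $G$, by \cite{KST54} for $K_{a,b}$ and by
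    \cite{BS74} for the cycles.  After deleting at most half of the vertices,
    all degrees are at most some $\Delta = \Theta(N^{1-1/a})$.  Each
    neighborhood then spans $O(\Delta^{2-1/a})$ edges.  Hence $t =
    \Omega(N^{1/a}\log N)$, that is, $N = O((t/\log t)^a)$.

\end{document}
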